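# Which oracle inequalities are possible?

Claude

*Autonomous unpublished manuscript*

## Abstract

We characterize the risk bounds attainable in Gaussian regression with squared loss, for every parameter set and in every dimension. If some estimator has risk at most $b(\theta)$ at noise level $\sigma$, then the kernel
$$e^{-\|\theta-\theta'\|^2/2\sigma^2}\big(b(\theta)+b(\theta')-\|\theta-\theta'\|^2\big)$$
is copositive. Conversely, if this kernel is copositive, then the same bound $b$ is attained at noise level $\sigma/4$, with exponential tails.

This determines the optimal rate of aggregation for each individual dictionary or function class under arbitrary misspecification, up to a universal factor in sample size. The criterion extends to random design with known design law. It also implies that Ingster's second-moment lower bound for signal detection is tight, up to a universal factor in signal strength, for every alternative. As an example, we find that the agnostic rate for $\beta$-Hölder functions on $[0,1]^d$ changes regime at $\beta=d/4$, rather than at the Donsker threshold $d/2$.

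## 1. The problem and previous results

Let $H$ be a separable real Hilbert space. We observe, coordinate by coordinate in an orthonormal basis,
$$Y=\theta+\sigma\xi,\qquad \theta\in\Theta\subset H,$$
where $\xi$ has independent $N(0,1)$ coordinates. Fixed-design regression with $n$ observations and unit noise is the case $H=\mathbb R^n$ with the empirical norm and $\sigma^2=1/n$.

Call $b:\Theta\to\mathbb R$ **attainable at level $\sigma$** if some estimator satisfies $E_\theta\|\hat\theta-\theta\|^2\le b(\theta)$ for all $\theta\in\Theta$. Minimax bounds, adaptive bounds and oracle inequalities all assert that some $b$ is attainable. In particular, aggregation over a class $T\subset H$ concerns the minimax regret
$$R_\sigma(T,\Theta)=\inf_{\hat\theta}\sup_{\theta\in\Theta}\big\{E_\theta\|\hat\theta-\theta\|^2-\operatorname{dist}(\theta,T)^2\big\}.$$
Here $T$ may be a dictionary, its convex hull, or its sparse combinations. The case $\Theta=T$ is well specified, and $\Theta=H$ is the agnostic or "M-open" case.

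The best previous results known to me are the following.

**Worst-case dictionaries.** Optimal rates of aggregation were found by Nemirovski [12], Tsybakov [19], and Rigollet and Tsybakov [17]. Yang and Dunson [21] study Dirichlet posteriors at these rates, including in the M-open case. The lower bounds concern the worst dictionary of a given size or rank, and do not determine the rate for a given dictionary.

**Well-specified models.** The Le Cam–Birgé theory relates minimax risk to metric entropy; see [20]. Neykov [13] and Prasadan and Neykov [14] determine $R_\sigma(T,T)$ up to constants for convex and star-shaped $T$.

**Misspecified models.** For random design and empirical entropy of order $\varepsilon^{-p}$, Rakhlin, Sridharan and Tsybakov [15] bound the regret by $n^{-2/(2+p)}$ for $p<2$ and by $n^{-1/p}$ for $p>2$. For large $p$, their lower-bound example gives $n^{-1/(p-1)}$.

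**Prior-dependent bounds.** Mourtada, Vaškevičius and Zhivotovskiy [11] sharpen the bounds of Leung and Barron [10] for exponential weights, and of Dai, Rigollet and Zhang [5] for $Q$-aggregation. They bound the risk by a local Gibbs average under the prior. This upper bound does not characterize the regret.

**Detection.** For an arbitrary set of directions, Abdalla, Paouris and Vershynin [1] bound the detection radius from below using Ingster's method [8]. They match this bound under regularity assumptions.

Wald's minimax theorem reduces attainability to the Bayes risks of all priors, but these are themselves values of high-dimensional estimation problems. The criterion below uses only finite sums over pairwise distances.

## 2. Results

**Definition.** A function $b:\Theta\to\mathbb R$ is **$\sigma$-positive** if, for all $\theta_1,\dots,\theta_m\in\Theta$ and $\nu_1,\dots,\nu_m\ge0$,
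$$\sum_{i,j}\nu_i\nu_j\,e^{-\|\theta_i-\theta_j\|^2/2\sigma^2}\Big(b(\theta_i)+b(\theta_j)-\|\theta_i-\theta_j\|^2\Big)\ge0.\tag{1}$$

Given a finitely supported probability $\nu=\sum_i\nu_i\delta_{\theta_i}$, its **$\sigma$-pair** is the random pair $(U,U')$ with
$$P(U=\theta_i,\ U'=\theta_j)\propto\nu_i\nu_j\,e^{-\|\theta_i-\theta_j\|^2/2\sigma^2}.$$
Condition (1) says that $\frac12E\|U-U'\|^2\le E\,b(U)$ for every $\sigma$-pair in $\Theta$.

For a probability $\rho$, write $\bar\rho$ for its mean and $\operatorname{Var}\rho=\int\|v-\bar\rho\|^2d\rho(v)$.

**Theorem 1.** Let $\Theta\subset H$ be any nonempty set, and let $b:\Theta\to\mathbb R$ be any function.

**(a)** If $b$ is attainable at level $\sigma$, then $b$ is $\sigma$-positive.

**(b)** If $b$ is $\sigma$-positive, then at noise level $\sigma/4$ there is an estimator with
$$E_\theta\exp\Big\{\frac{2}{5\sigma^2}\big(\|\hat\theta-\theta\|^2-b(\theta)\big)\Big\}\le1\qquad\text{for all }\theta\in\Theta.$$
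In particular, $b$ is attainable at level $\sigma/4$, and $P_\theta\big(\|\hat\theta-\theta\|^2>b(\theta)+\frac52\sigma^2x\big)\le e^{-x}$ for all $x>0$.

**(c)** If $\Theta$ is a compact subset of $\mathbb R^d$, there is a prior $\nu$ on $\Theta$ such that (b) holds for the mean of the minimizer of
$$\rho\ \mapsto\ \|Y-\bar\rho\|^2+\tfrac58\operatorname{Var}\rho+\sigma^2\,\mathrm{KL}(\rho\|\nu).\tag{2}$$

No constant multiplies $b$, and no remainder is added to the expected risk. This is essential in misspecified problems, where $\operatorname{dist}(\theta,T)^2$ can be arbitrarily larger than the regret.

The estimator (2) is a $Q$-aggregate [2, 16, 5]. So on a compact parameter set, every estimator is matched at every $\theta$ by a $Q$-aggregate with sixteen times as much data. On any parameter set, every oracle inequality in expectation becomes an exponential deviation inequality at the same cost.

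For the regret, define
$$\Gamma_\sigma(T,\Theta)=\sup_{\sigma\text{-pairs in }\Theta}E\Big[\tfrac12\|U-U'\|^2-\operatorname{dist}(U,T)^2\Big].$$

**Corollary 2 (the rate of aggregation for every class).** For all nonempty $T,\Theta\subset H$,
$$\Gamma_\sigma(T,\Theta)\le R_\sigma(T,\Theta)\le\Gamma_{4\sigma}(T,\Theta).$$
If $T$ and $\Theta$ are star-shaped about a common point, then $\Gamma_{L\sigma}\le L^2\Gamma_\sigma$ for $L\ge1$, and hence
$$\Gamma_\sigma\le R_\sigma\le16\,\Gamma_\sigma.$$

The star-shaped case covers convex, linear and sparse linear aggregation of any dictionary.

For detection of a nonempty set $A\subset H$, define
$$\operatorname{err}_\sigma(A)=\inf_\phi\Big\{E_0\phi+\sup_{\theta\in A}E_\theta(1-\phi)\Big\},\qquad \mathcal E_\sigma(A)=\inf_\mu\iint e^{\langle\theta,\theta'\rangle/\sigma^2}d\mu\,d\mu .$$
The infima are over randomized tests $\phi$ and finitely supported probabilities $\mu$ on $A$.

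**Theorem 3 (the second-moment method is always tight).** For every $A$,
$$\operatorname{err}_\sigma(A)\ge\frac1{1+\mathcal E_\sigma(A)},\qquad\qquad \operatorname{err}_{\sigma/10}(A)\le\frac1{\mathcal E_\sigma(A)}.$$

The first inequality is classical; the converse is the new part. For a set $T$ of unit vectors, let $r(T)$ be the smallest $r$ at which $rT$ can be detected in unit noise with both errors at most $0.1$. Put
$$\kappa(T)=\inf_\mu\ \sup_{p\ge1}\big(E|\langle t,t'\rangle|^p/p!\big)^{1/p},$$
where $t,t'$ are independent with law $\mu$ on $T$. It is shown in [1] that $r(T)\gtrsim\kappa(T)^{-1/2}$. We deduce that
$$r(T)\le64\,\kappa(T)^{-1/2}\quad\text{for every }T,\tag{3}$$
which removes the regularity assumption from their worst-case theorem.

Next let $Q$ be a known design law with $H=L^2(Q)$ separable, and let $\Theta\subset B=\{f:|f|\le\frac12\}$. The **bounded model** consists of all laws of $(X,Y)$ with $X\sim Q$, $|Y|\le1$, and regression function $f\in\Theta$. The loss is $\|\hat f-f\|^2_{L^2(Q)}$.

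**Theorem 4 (random design).** Each of the following statements implies the next.

1. $b$ is $\sqrt{48/n}$-positive.
2. $b$ is attainable in the Gaussian model at level $\sqrt{3/n}$.
3. $b$ is attainable from $n$ independent observations in the bounded model.
4. $b$ is attainable in the Gaussian model at level $1/\sqrt{2n}$.
5. $b$ is $1/\sqrt{2n}$-positive.

No smoothness or entropy condition is needed. In particular, the minimax regret $V_n(T)$ in the bounded model with $\Theta=B$ satisfies
$$\Gamma_{1/\sqrt{2n}}(T,B)\le V_n(T)\le\Gamma_{\sqrt{48/n}}(T,B).$$

**Theorem 5 (two explicit rates).**

**(a)** Let $T\subset\mathbb R^d$ be an ellipsoid with semi-axes $a_j>0$. Let $\lambda>0$ solve $\lambda=\sigma^2\sum_j\min(1,a_j^4/\lambda^2)$. Then
$$\lambda/4\le R_\sigma(T,\mathbb R^d)\le3\lambda/2.$$

**(b)** Let $Q$ be uniform on $[0,1]^d$, let $0<\beta\le1$, and let $T=\{t\in B:|t(x)-t(x')|\le\|x-x'\|_\infty^\beta\}$. With constants depending on $\beta$ and $d$,
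$$V_n(T)\asymp\begin{cases}n^{-2\beta/(2\beta+d)},&\beta>d/4,\\ n^{-\beta/(d-\beta)},&\beta<d/4.\end{cases}$$
For $\beta=d/4$ and $n\ge2$, we have $n^{-1/3}\lesssim V_n(T)\lesssim n^{-1/3}\log n$. The upper bounds hold for every known $Q$.

For the unit ball of $\mathbb R^d$ and $\sigma=1$, the regret is of order $d^{1/3}$. This is neither the well-specified risk, of order $1$, nor the Gaussian width, of order $d^{1/2}$. For Lipschitz functions, the regret is $n^{-2/5}$ when $d=3$ and $n^{-1/(d-1)}$ when $d\ge5$. The bound of [15], which does not need to know $Q$, is $n^{-1/d}$ in both cases.

## 3. The basic identity for pairs

By scaling, we take $\sigma=1$ until Theorem 1 is proved.

For a compactly supported prior $\nu$ and a point $\theta$, define the probability
$$\nu_\theta(dv)\propto e^{-\|v-\theta\|^2/2}\,\nu(dv).$$
With $V\sim\nu_\theta$ independent of $\xi$, put
$$r_\nu(\theta)=E\big\|\theta-E[V\mid V+\xi]\big\|^2 .$$

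**Lemma 6.** Let $(U,U')$ be the $1$-pair of a finitely supported $\nu$, independent of $\xi$. For every estimator $\hat\theta$,
$$E\,r_\nu(U)=\tfrac12E\|U-U'\|^2\le E\|\hat\theta(U+\xi)-U\|^2 .$$

*Proof.* Put $Z=U+U'+\xi$. Relative to the law of $\xi$, the joint density of $(U,U',Z)$ at $(\theta_i,\theta_j,z)$ is proportional to
$$\nu_i\nu_j\,e^{-\|\theta_i-\theta_j\|^2/2}\,e^{\langle z,\theta_i+\theta_j\rangle-\|\theta_i+\theta_j\|^2/2}
=\big(\nu_ie^{\langle z,\theta_i\rangle-\|\theta_i\|^2}\big)\big(\nu_je^{\langle z,\theta_j\rangle-\|\theta_j\|^2}\big).$$
So $U$ and $U'$ are independent and identically distributed given $Z$. If $m(Z)$ is their common conditional mean, then
$$\tfrac12E\|U-U'\|^2=E\|U-m(Z)\|^2 .$$

We have $m(Z)=E[U\mid Z,U']$, while $\hat\theta(U+\xi)=\hat\theta(Z-U')$ is a function of $(Z,U')$. This proves the inequality.

Given $U=\theta$, the law of $U'$ is $\nu_\theta$. Also $E[U'\mid U,U'+\xi]=E[U'\mid U,Z]=m(Z)$. Hence $r_\nu(U)=E[\|U-m(Z)\|^2\mid U]$, which proves the equality. ∎

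Theorem 1(a) follows at once. For the converse, we show that $r_\nu$ is itself an attainable risk bound at level $1/4$.

## 4. A risk bound for $Q$-aggregation

**Proposition 7.** Let $\nu$ be a compactly supported probability on $\mathbb R^d$. Let $Y=\theta+\xi/4$, and let $\hat\theta$ be the mean of the minimizer of (2) with $\sigma=1$. For every $\theta\in\mathbb R^d$,
$$E\exp\big\{\tfrac25\big(\|\hat\theta-\theta\|^2-r_\nu(\theta)\big)\big\}\le1 .$$

Comparing with $\nu_\theta$ is Catoni's localization idea [4], as used in [11]. Up to the choice of temperature, the bound in [11] is $\int\|v-\theta\|^2d\nu_\theta$. Averaged over $\theta=U$, that equals $E\|U-U'\|^2$, which is twice the lower bound in Lemma 6. Replacing it by $r_\nu$ removes this factor of two. The new ingredient is the coupling in Lemma 8.

Let $\gamma=N(0,I_d)$. We use three standard facts.

**(F1)** (Donsker–Varadhan.) $\int g\,d\rho\le\mathrm{KL}(\rho\|P)+\log\int e^g\,dP$.

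**(F2)** (Talagrand [18].) Any $X\sim\mu$ can be coupled with $G\sim\gamma$ so that $E\|X-G\|^2\le2\,\mathrm{KL}(\mu\|\gamma)$.

**(F3)** (Entropy and variance decay for the Ornstein–Uhlenbeck semigroup [7, 3].) Let $G=\frac12G_0+\frac{\sqrt3}2\xi_1$, with $\xi_1\sim\gamma$ independent of $G_0$. Then
$$\mathrm{KL}(\operatorname{law}G\,\|\,\gamma)\le\tfrac14\,\mathrm{KL}(\operatorname{law}G_0\,\|\,\gamma).$$
If $G_0\sim\gamma$ and $h(G_0)$ is a centered square-integrable vector, then $E\|E[h(G_0)\mid G]\|^2\le\frac14E\|h(G_0)\|^2$.

We write $I$ for mutual information.

**Lemma 8.** Let $u$ be a bounded centered random vector in $\mathbb R^d$. Let $X=u+\xi_0$ with $\xi_0\sim\gamma$ independent of $u$, and put $\Delta=E\|E[u\mid X]\|^2$. There is a coupling of $u$ with $G\sim\gamma$ such that
$$E\|E[u\mid G]\|^2\le\frac\Delta4,\qquad I(u;G)+\tfrac18E\|u\|^2-\tfrac12E\langle G,u\rangle\le\frac\Delta8 .$$

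*Proof.* Let $K=\mathrm{KL}(\operatorname{law}X\|\gamma)$. The chain rule gives $I(u;X)=\frac12E\|u\|^2-K$.

By (F2), choose $G_0\sim\gamma$ with $E\|X-G_0\|^2\le2K$, conditionally independent of $u$ given $X$. Put $G=\frac12G_0+\frac{\sqrt3}2\xi_1$, with $\xi_1\sim\gamma$ independent of everything else.

The vector $h(G_0)=E[u\mid G_0]=E[E[u\mid X]\mid G_0]$ is centered and has second moment at most $\Delta$. Since $E[u\mid G]=E[h(G_0)\mid G]$, the first claim follows from (F3).

Both $G$ and $G_0$ have law $\gamma$. Applying (F3) conditionally on $u$, and then the data-processing inequality, gives
$$I(u;G)\le\tfrac14I(u;G_0)\le\tfrac14I(u;X)=\tfrac18E\|u\|^2-\tfrac14K .$$
By conditional independence and Cauchy–Schwarz,
$$2E\langle G,u\rangle=E\langle G_0,u\rangle=E\|u\|^2+E\big\langle G_0-X,\,E[u\mid X]\big\rangle\ge E\|u\|^2-\sqrt{2K\Delta}.$$
When we substitute these two bounds into the second claim, the terms in $E\|u\|^2$ cancel. What remains is $\frac14(\sqrt{2K\Delta}-K)\le\Delta/8$. ∎

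*Proof of Proposition 7.* The objective (2) is lower semicontinuous on the weakly compact set of probabilities on $\operatorname{supp}\nu$. It equals $\frac38\|\bar\rho\|^2+\mathrm{KL}(\rho\|\nu)$ plus an affine function of $\rho$. So it has a unique minimizer $\hat\rho$. By strong convexity in $\bar\rho$, the mean of $\hat\rho$ is continuous in $Y$.

**Step 1: rewriting the objective.** Fix $\theta$, and write $Y=\theta+z/4$. Let $c$ be the mean of $\nu_\theta$, and put $e=c-\theta$. For a probability $\rho$, put $y=\bar\rho-c$ and
$$J_z(\rho)=\mathrm{KL}(\rho\|\nu_\theta)+\tfrac18\int\|v-c\|^2d\rho-\tfrac12\langle z,y\rangle .$$
Up to terms that do not depend on $\rho$,
$$\|Y-\bar\rho\|^2=\|e+y\|^2-\tfrac12\langle z,y\rangle,$$
$$\mathrm{KL}(\rho\|\nu)=\mathrm{KL}(\rho\|\nu_\theta)-\tfrac12\|e+y\|^2-\tfrac12\operatorname{Var}\rho .$$
Also $\operatorname{Var}\rho=\int\|v-c\|^2d\rho-\|y\|^2$. Hence (2) equals, up to such terms,
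$$F(\rho)=J_z(\rho)+\langle e,y\rangle+\tfrac38\|y\|^2 .$$
By (F1), $J_z(\rho)\ge-\log L(z)$ for every $\rho$, where
$$L(z)=\int e^{\langle z,v-c\rangle/2-\|v-c\|^2/8}\,d\nu_\theta(v),\qquad\int L\,d\gamma=1 .$$

**Step 2: a deterministic inequality.** Put $\hat y=\hat\theta-c$. Since $J_z$ is convex, optimality of $\hat\rho$ gives
$$F(\hat\rho)+\tfrac38\|\hat y-y\|^2\le F(\rho)\qquad\text{for every }\rho.$$
Multiplying by two and using $J_z(\hat\rho)\ge-\log L(z)$, we get
$$2\langle e,\hat y\rangle+\tfrac32\|\hat y\|^2-\tfrac32\langle\hat y,y\rangle\le2\langle e,y\rangle+2J_z(\rho)+2\log L(z).$$
Now $\frac32\langle\hat y,y\rangle-\frac12\|\hat y\|^2\le\frac98\|y\|^2$. So the loss $\ell(z)=\|\hat\theta-\theta\|^2=\|e+\hat y\|^2$ satisfies, for every $z$ and $\rho$,
$$\ell(z)\le\|e\|^2+2\langle e,y\rangle+\tfrac98\|y\|^2+2J_z(\rho)+2\log L(z).\tag{4}$$

**Step 3: the comparison measure.** Apply Lemma 8 to $u=V-c$, where $V\sim\nu_\theta$. Note that $r_\nu(\theta)=\|e\|^2+\Delta$.

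Let $\rho_G$ be the conditional law of $V$ given $G$, and put $y_G=E[u\mid G]$. Since $E\,\mathrm{KL}(\rho_G\|\nu_\theta)=I(u;G)$, the lemma gives
$$Ey_G=0,\qquad E\|y_G\|^2\le\Delta/4,\qquad EJ_G(\rho_G)\le\Delta/8 .\tag{5}$$

**Step 4: tilting the noise.** The function $\ell$ is bounded. Define the probability $d\mu\propto e^{2\ell/5}d\gamma$, and put $k=\mathrm{KL}(\mu\|\gamma)$. Then
$$\log\int e^{2\ell/5}d\gamma=\tfrac25\int\ell\,d\mu-k .\tag{6}$$
By (F2), couple $W\sim\mu$ with $G$ so that $E\|W-G\|^2\le2k$. By (F1), $E\log L(W)\le k$. By (5),
$$2EJ_W(\rho_G)=2EJ_G(\rho_G)+E\langle G-W,y_G\rangle\le\frac\Delta4+\sqrt{\frac{k\Delta}2}\le\frac\Delta2+\frac k2 .$$
Take $z=W$ and $\rho=\rho_G$ in (4), and take expectations:
$$\int\ell\,d\mu\le\|e\|^2+\tfrac9{32}\Delta+\tfrac12\Delta+\tfrac52k\le r_\nu(\theta)+\tfrac52k .$$
Substituting in (6) finishes the proof. ∎

## 5. Proofs of Theorem 1 and Corollary 2

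Assume that $b$ is $1$-positive. By Proposition 7, it suffices to find a prior with $r_\nu\le b$ on $\Theta$.

**Finite sets.** Let $\Theta=\{\theta_1,\dots,\theta_m\}$. After projecting onto its span, we may work in $\mathbb R^d$. For $\nu$ in the probability simplex, define the continuous functions
$$g_i(\nu)=\Big(\sum_j\nu_je^{-\|\theta_i-\theta_j\|^2/2}\Big)\big(r_\nu(\theta_i)-b(\theta_i)\big).$$
Lemma 6 and (1) give $\sum_i\nu_ig_i(\nu)\le0$ for every $\nu$.

We use the standard fixed-point argument for the existence of equilibria. By Brouwer's theorem, the map
$$\nu\mapsto\frac{\nu+g^+(\nu)}{1+\sum_ig_i^+(\nu)}$$
has a fixed point, where $g^+$ is the coordinatewise positive part. At that point $g^+=s\nu$, with $s=\sum_ig_i^+$. If $s>0$, then $\sum_i\nu_ig_i=s\sum_i\nu_i^2>0$, a contradiction. So $s=0$, and $r_\nu(\theta_i)\le b(\theta_i)$ for all $i$.

**Compact sets in $\mathbb R^d$.** Write $r_\nu(\theta)$ as an integral using Bayes' formula. Dominated convergence then shows that $\nu\mapsto r_\nu(\theta)$ is weakly continuous on the probabilities on $\Theta$. The sets $\{\nu:r_\nu(\theta)\le b(\theta)\}$ are therefore compact. They have the finite intersection property by the finite case, so they have a common point. This proves (c).

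**Arbitrary sets.** Part (b) follows from the finite case and the next lemma, applied with $\psi_\theta(x)=e^{2\|x-\theta\|^2/5}$ and $c_\theta=e^{2b(\theta)/5}$.

**Lemma 9.** Let $(P_\theta)_{\theta\in\Theta}$ be mutually absolutely continuous. Let $\psi_\theta(x)$ be $\|x-\theta\|^2$ or $e^{2\|x-\theta\|^2/5}$. Suppose that for every finite $\Theta_0\subset\Theta$ and every $\varepsilon>0$, some estimator satisfies $E_\theta\psi_\theta(\hat\theta)\le c_\theta+\varepsilon$ on $\Theta_0$. Then some estimator satisfies $E_\theta\psi_\theta(\hat\theta)\le c_\theta$ on all of $\Theta$.

*Proof.* Fix $\theta_0\in\Theta$. By mutual absolute continuity, the sets
$$C_{\theta,\varepsilon}=\{\hat\theta\in L^2(P_{\theta_0};H):E_\theta\psi_\theta(\hat\theta)\le c_\theta+\varepsilon\}$$
are well defined. They are convex. They are also norm closed, by Fatou's lemma along an almost surely convergent subsequence, and hence weakly closed. The set $C_{\theta_0,1}$ is bounded, so it is weakly compact. The finite intersection property gives a common point. ∎

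This completes the proof of Theorem 1.

*Proof of Corollary 2.* For a constant $r$, the function $\operatorname{dist}(\cdot,T)^2+r$ is $\sigma$-positive exactly when $r\ge\Gamma_\sigma$. So the first claim follows from Theorem 1.

For the second, translate the common center to $0$. If $(U,U')$ is an $L\sigma$-pair in $\Theta$, then $(U/L,U'/L)$ is a $\sigma$-pair in $\Theta$. Also $\operatorname{dist}(U/L,T)\le\operatorname{dist}(U,T)/L$. Hence $\Gamma_\sigma\ge L^{-2}\Gamma_{L\sigma}$. ∎

**Remark (Bayes risks).** By symmetric Sinkhorn scaling, every finitely supported prior $\pi$ is the marginal of a $\sigma$-pair. This pair is the entropic optimal transport plan from $\pi$ to itself; see [6]. Write $\operatorname{mmse}_\sigma(\pi)$ for the Bayes risk at level $\sigma$. Lemma 6 and Proposition 7 give
$$\operatorname{mmse}_{\sigma/4}(\pi)\le\tfrac12E\|U-U'\|^2\le\operatorname{mmse}_\sigma(\pi).$$

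## 6. Detection

*Proof of Theorem 3.* For a finitely supported prior $\mu$ on $A$, let $\Lambda$ be the likelihood ratio of the mixture $P_\mu$ with respect to $P_0$. Then $E_\mu\Lambda=\iint e^{\langle\theta,\theta'\rangle/\sigma^2}d\mu\,d\mu$, and
$$\operatorname{err}_\sigma(A)\ge E_0\min(1,\Lambda)\ge E_\mu\frac1{1+\Lambda}\ge\frac1{1+E_\mu\Lambda}.$$
This proves the first inequality.

For the second, take $\sigma=1$ and put $a=\log\mathcal E_1(A)$. We claim that $b(\theta)=\|\theta\|^2-a$ is $1$-positive on $A$.

Put $q_{ij}=\langle\theta_i,\theta_j\rangle$, and let $w_i\propto\nu_ie^{-\|\theta_i\|^2/2}$ sum to one. The left side of (1) is a positive multiple of $\sum w_iw_je^{q_{ij}}(q_{ij}-a)$. Let $M=\sum w_iw_je^{q_{ij}}$, so that $M\ge e^a$. Jensen's inequality for $x\log x$ gives
$$\sum w_iw_je^{q_{ij}}q_{ij}\ge M\log M\ge Ma,$$
which proves the claim.

Theorem 1(b) now provides an estimator, based on an observation with precision (inverse variance) $16$, such that
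$$E_\theta\exp\big\{\tfrac25\|\hat\theta\|^2-\tfrac45\langle\hat\theta,\theta\rangle\big\}\le e^{-2a/5}\qquad\text{for all }\theta\in A.$$
Take an independent observation $Y'$ with precision $8/5$, and put
$$S=\tfrac45\langle\hat\theta,Y'\rangle-\tfrac15\|\hat\theta\|^2-\tfrac a5 .$$
Given $\hat\theta$, the variable $S$ is Gaussian with variance $\frac25\|\hat\theta\|^2$. Therefore
$$E_0e^S=e^{-a/5},\qquad E_\theta e^{-S}\le e^{-a/5}\quad\text{for }\theta\in A.$$
The test $\phi=e^S/(e^S+e^{-S})$ satisfies $\phi\le e^S/2$ and $1-\phi\le e^{-S}/2$. Its total error is thus at most $e^{-a/5}$.

Using auxiliary noise, both observations can be generated from a single observation with precision at least $88/5$. After rescaling, precision $88/(5\sigma^2)$ suffices for error $\mathcal E_\sigma(A)^{-1/5}$.

Apply this with $\sigma/\sqrt5$ in place of $\sigma$. Jensen's inequality gives $\mathcal E_{\sigma/\sqrt5}\ge\mathcal E_\sigma^5$. So precision $88/\sigma^2$, and hence also $100/\sigma^2$, suffices for error $1/\mathcal E_\sigma(A)$. ∎

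*Proof of (3).* Let $s^2>40/\kappa(T)$, and suppose that $\mathcal E_1(sT)<20$. Then some $\mu$ satisfies $Ee^q<20$, where $q=s^2\langle t,t'\rangle$.

All the moments $Eq^k=s^{2k}\|Et^{\otimes k}\|^2$ are nonnegative. Hence
$$Ee^{|q|}\le2E\cosh q\le2Ee^q<40.$$
This gives $E|q|^p\le40\,p!$ for all $p\ge1$, so $\kappa(T)\le40/s^2$, a contradiction.

Thus $\mathcal E_1(sT)\ge20$, and the test above detects $10sT$ in unit noise with total error at most $1/20$. Rounding it to a deterministic test at most doubles the errors. Finally, $10\sqrt{40}<64$. ∎

## 7. Random design

*Proof of Theorem 4.* The implications 1⇒2 and 4⇒5 are Theorem 1.

The bounded model has the same attainable bounds as its submodel with $Y\in\{-1,1\}$. Indeed, we can replace $Y$ by a random sign with conditional mean $Y$, and then average the estimator over this randomization. We work in this binary model, whose laws are mutually absolutely continuous.

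We compare Bayes risks one observation at a time. This follows the pattern of the tensorization of the "less noisy" order of Körner and Marton [9].

Let $f$ have a finitely supported prior with mean $m$. Let $u=f-m$, let $u'$ be an independent copy, and let $\Sigma$ be the covariance operator of $u$. Put $c_x=E[u(x)u]\in H$ and
$$h=\operatorname{tr}\Sigma^2=E\langle u,u'\rangle^2=\int\|c_x\|^2dQ(x).$$
An observation $O$ lowers the Bayes risk by its *gain* $E\|E[u\mid O]\|^2$.

**One binary observation.** By Bayes' formula, $E[u\mid X,Y]=Yc_X/(1+Ym(X))$. So the gain is
$$\int\frac{\|c_x\|^2}{1-m(x)^2}\,dQ(x)\ \in\ \big[h,\tfrac43h\big].$$

**One Gaussian observation with precision $2$.** The gain is at least $2E\langle u,\delta\rangle-E\|\delta\|^2$ for any statistic $\delta$. Take $\delta=\frac43\Sigma(u+\xi/\sqrt2)$. Since $\|\Sigma\|\le E\|u\|^2\le\frac14$, the gain is at least
$$\tfrac83h-\tfrac{16}9\big(\operatorname{tr}\Sigma^3+\tfrac h2\big)\ge\tfrac43h .$$

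**One Gaussian observation with precision $1/3$.** Put $\Lambda_u=\exp(\langle u,\xi\rangle/\sqrt3-\|u\|^2/6)$ and $q=\langle u,u'\rangle$. Jensen's inequality gives $E_u\Lambda_u\ge e^{-1/6}$. Also $Eq=0$ and $|q|\le1$. So the gain is
$$E_\xi\frac{\|E_u[u\Lambda_u]\|^2}{E_u\Lambda_u}\le e^{1/6}E\big[q\,e^{q/3}\big]=e^{1/6}E\big[q(e^{q/3}-1)\big]\le e^{1/6}(e^{1/3}-1)\,h\le h .$$

**Replacing all $n$ observations.** For every finitely supported prior, the gain of a binary observation therefore lies between the gains of Gaussian observations with precisions $1/3$ and $2$.

Replace the $n$ observations one at a time. At each step, apply this comparison to the posterior given the other $n-1$ observations. It follows that the Bayes risk $\mathcal B_n(\pi)$ of the binary model satisfies
$$\operatorname{mmse}_{1/\sqrt{2n}}(\pi)\le\mathcal B_n(\pi)\le\operatorname{mmse}_{\sqrt{3/n}}(\pi).\tag{7}$$

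**From Bayes risks to attainability.** In either model, $b$ is attainable if and only if every finitely supported $\pi$ has Bayes risk at most $\int b\,d\pi$. Necessity is clear.

For sufficiency, fix a finite $\Theta_0$ and $\varepsilon>0$. The vectors in $\mathbb R^{\Theta_0}$ that dominate the risk vector of some estimator form a convex, upward closed set. If $b+\varepsilon$ lay outside this set, a separating hyperplane would give a prior with Bayes risk at least $\int b\,d\pi+\varepsilon$. So $b+\varepsilon$ is attainable on $\Theta_0$, and Lemma 9 applies.

Together with (7), this proves 2⇒3⇒4. ∎

## 8. Proof of Theorem 5

We use two elementary bounds.

**Cubes.** Let $e_j$ be finitely many orthonormal vectors. Suppose that $\sum\pm v_je_j\in\Theta$ and $\sum\pm\tau_je_j\in T$ for all choices of signs. Take $\nu$ uniform on the first cube. The coordinate pairs $(U_j,U'_j)$ of its $\sigma$-pair are independent, and
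$$EU_jU'_j=v_j^2\tanh(v_j^2/\sigma^2)\le v_j^4/\sigma^2.$$
Also $\operatorname{dist}(U,T)^2\le\sum_j(v_j-\tau_j)^2$. Hence
$$\Gamma_\sigma(T,\Theta)\ge\sum_j\big(2v_j\tau_j-\tau_j^2-v_j^4/\sigma^2\big).\tag{8}$$

**Shrinkage.** Consider the estimator $cY$, with $0<c\le1$, on a subspace of dimension $D$. For all $\theta,t$ in that subspace,
$$E\|cY-\theta\|^2-\|\theta-t\|^2\le c^2\sigma^2D+\frac{\|t\|^2}{2c}\mathbf 1_{\{c<1\}}.\tag{9}$$
Indeed, the maximum over $\theta$ of $(1-c)^2\|\theta\|^2-\|\theta-t\|^2$ equals $\|t\|^2\frac{(1-c)^2}{c(2-c)}$.

**Part (a).** Take $\sigma=1$, and put $q_j=\min(1,a_j^2/\lambda)$, so that $\sum q_j^2=\lambda$. Applying (9) with $c=q_j$ in coordinate $j$ gives regret at most $\lambda+\lambda/2$.

For the lower bound, take $v_j=\sqrt{q_j/2}$ and $\tau_j=q_jv_j$. Then $\sum\tau_j^2/a_j^2\le\sum q_j^2/(2\lambda)\le1$, so the second cube lies in $T$. By (8),
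$$\Gamma_1\ge\sum_j\big(q_j^2-q_j^3/2-q_j^2/4\big)\ge\lambda/4 .$$

**Part (b), upper bounds.** By Theorem 4, we may work in the Gaussian model with $\sigma^2=3/n$.

Let $\Pi_j$ be the projection in $L^2(Q)$ onto functions constant on dyadic cubes of side $2^{-j}$, and let $\Pi_{-1}=0$. Level $j$, the range of $\Pi_j-\Pi_{j-1}$, has dimension at most $2^{jd}$. For $t\in T$,
$$\|t-\Pi_jt\|\le2^{-j\beta},\qquad\|(\Pi_j-\Pi_{j-1})t\|\le2\cdot2^{-j\beta}.$$

Shrink each level $j\le J$ by the factor $c_j=\min\{1,(n2^{-j(d+2\beta)})^{1/3}\}$, and estimate the remaining component by zero. The remaining component contributes at most $2\|f\|\,\|t-\Pi_Jt\|\le2^{-J\beta}$ to the regret against $t$. By (9),
$$V_n(T)\lesssim n^{-2\beta/(2\beta+d)}+n^{-1/3}\sum_{j\le J:\ c_j<1}2^{j(d-4\beta)/3}+2^{-J\beta}.$$

If $\beta>d/4$, the middle term is $O(n^{-2\beta/(2\beta+d)})$ uniformly in $J$, and we take $J$ large. If $\beta\le d/4$, take $2^J\asymp n^{1/(d-\beta)}$. This gives $O(n^{-\beta/(d-\beta)})$ for $\beta<d/4$, and $O(n^{-1/3}\log n)$ for $\beta=d/4$.

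**Part (b), lower bounds.** Divide $[0,1]^d$ into $m^d$ equal cubes with centers $x_k$. Put $\varphi_k(x)=(1-2m\|x-x_k\|_\infty)_+$. These functions are orthogonal, and $\|\varphi_k\|^2=c_0m^{-d}$ for a constant $c_0=c_0(d)\in(0,1]$.

With $\varepsilon=m^{-\beta}/2$, every function $\varepsilon\sum\pm\varphi_k$ lies in $T$. For $0<a\le\frac12$, every function $a\sum\pm\varphi_k$ lies in $B$. Theorem 4 and (8) give
$$V_n(T)\ge c_0\big(2a\varepsilon-\varepsilon^2-2na^4m^{-d}\big).$$

Taking $a=\varepsilon$ and $m=\lceil n^{1/(d+2\beta)}\rceil$ gives $V_n(T)\ge c_0m^{-2\beta}/8$. For $\beta\le d/4$, taking $a=\frac12$ and $m=\lceil n^{1/(d-\beta)}\rceil$ gives $V_n(T)\ge c_0m^{-\beta}/8$. ∎

## 9. Scope

The factor $4$ in Theorem 1 is not optimized, but it cannot be replaced by any $L<2$. On two points at distance $D$, the constant $b=\frac12D^2e^{-D^2/2}$ is $1$-positive. At noise level $1/L$, the minimax risk is at least $\frac14D^2\,P(N(0,1)>LD/2)$, and this exceeds $b$ for large $D$.

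The prior in Theorem 1(c) comes from a fixed-point argument, and no efficient algorithm is claimed. The functional $\Gamma_\sigma$ is variational, so evaluating it for a given class can take work. In random design, the results concern expected risk and assume that the design law is known.
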